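\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gad}{G_{\rm ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Simple groups of type $E_7$ as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12F12; Secondary 20G41, 20D06}

\begin{abstract}
Let $p \geqs 5$ be a prime and let $S=E_7(p)$ be the corresponding finite simple group. We prove that $S$ is the Galois group of a regular extension of $\Q(t)$, and hence a Galois group over $\Q$, whenever one of $2,3,7,11,19$ is a quadratic non-residue modulo $p$. These primes have density $31/32$. We also show that ${\rm Aut}(S)$ is a Galois group over $\Q$ for every $p \geqs 5$. Both results come from a seven-parameter family of rigid triples in the algebraic group, which we analyse on the adjoint module without using character theory. This complements the known realizations of $G_2(p)$, $F_4(p)$ and $E_8(p)$.
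\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $S$ be a finite simple group of exceptional Lie type. The inverse Galois problem asks whether $S$ is the Galois group of an extension of $\Q$. We say that a finite group is \emph{regular over} a number field $K$ if it is the Galois group of an extension of $K(t)$ in which $K$ is algebraically closed. By Hilbert's irreducibility theorem, such a group is a Galois group over $K$.

Most of what is known comes from the rigidity method (see \cite{MM,Serre}). Feit and Fong \cite{FF} used it to treat $G_2(p)$ for $p>5$. Malle \cite{Malle} realized most exceptional groups over the maximal abelian extension of $\Q$, and he obtained $F_4(p)$, $E_6(p)$ and $E_8(p)$ over $\Q$ for $p$ in certain congruence classes. Yun \cite{Yun} constructed local systems of types $G_2$, $E_7$ and $E_8$ on $\mathbb{P}^1 \setminus \{0,1,\infty\}$, and deduced that $E_8(p)$ is a Galois group over $\Q$ for large $p$. His work suggested a triple consisting of an involution, a unipotent element and a regular unipotent element. Using this triple, Guralnick and Malle \cite{GM} proved that $E_8(p)$ is regular over $\Q$ for $p \geqs 7$, and Guralnick, L\"ubeck and Yu \cite{GLY} did the same for $F_4(p)$ with $p \geqs 5$.

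Type $E_7$ is absent from these results over $\Q$. Here the simple group has index two in the adjoint group, and the unipotent classes in the above triple are not rational in the simple group. To our knowledge, no simple group of type $E_7$ has previously been realized over $\Q$. We fill this gap.

\begin{theorem}\label{t:main}
Let $p \geqs 5$ be a prime and suppose that at least one of
$$2, \; 3, \; 7, \; 11, \; 19$$
is a quadratic non-residue modulo $p$. Then the simple group $E_7(p)$ and its automorphism group $E_7(p).2$ are regular over $\Q$. In particular, both are Galois groups over $\Q$.
\end{theorem}

\begin{remark}
The following points clarify the scope of Theorem \ref{t:main}.
\begin{itemize}
\item[(a)] The hypothesis holds for a set of primes of density $31/32$. This set contains every prime $p \geqs 5$ with $p \not\equiv \pm 1 \pmod{24}$, and every prime with $5 \leqs p<167$. We do not settle the problem for the simple group when $p \leqs 3$, or when all five numbers are squares modulo $p$.
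\item[(b)] The statement resembles Shih's theorem \cite{Shih} that ${\rm PSL}_2(p)$ is regular over $\Q$ if $2$, $3$ or $7$ is a non-residue modulo $p$. The passage to a subgroup of index two at the end of our proof is a standard device (see \cite{MM,Serre}).
\item[(c)] No computer calculations are made in the proof. The classification of finite simple groups enters only through Theorem \ref{t:irr} below.
\end{itemize}
\end{remark}

With no condition on residues, we obtain the following. It concerns the triple with a regular unipotent element, so for large $p$ it is closely related to the local system of type $E_7$ in \cite{Yun}.

\begin{theorem}\label{t:all}
Let $p \geqs 5$ be a prime and set $p^*=(-1)^{(p-1)/2}p$. Then $E_7(p).2$ is a Galois group over $\Q$, and $E_7(p)$ is regular over $\Q(\sqrt{p^*})$.
\end{theorem}

To prove Theorem \ref{t:main}, we keep the first two classes of the triple and allow the third to vary. Let $G$ be the simply connected group of type $E_7$ over $k=\overline{\mathbb{F}}_p$, let $\Gad$ be the adjoint group and set $V={\rm Lie}(G)$. Let $X$ be the class of elements of order $4$ in $G$ with centralizer of type $A_7$, and let $Y$ be the unipotent class labelled $4A_1$. We call a semisimple element $z \in G$ \emph{admissible} if $-1$ is not an eigenvalue of $z$ on $V$.

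\begin{theorem}\label{t:rigid}
Suppose $p \geqs 5$ and $z \in G$ is admissible.
\begin{itemize}
\item[{\rm (i)}] The pairs $(x,y) \in X \times Y$ for which the semisimple part of $xy$ is conjugate to $z$ form a single $G$-orbit. For each such pair, $xy$ is a regular element of $G$.
\item[{\rm (ii)}] If $p=5$, assume that $C_G(z)$ has a subgroup of type $E_6$. Then for each such pair, the image of $\la x,y \ra$ in $\Gad$ is irreducible on $V$ and has socle $E_7(p^a)$ for some $a \geqs 1$.
\end{itemize}
\end{theorem}

Part of our argument resembles the method by which Burness and Testerman \cite{BT} determine the subgroups ${\rm PSL}_2(p)$ containing a regular unipotent element $u$. They place $u$ in an $A_1$-type subgroup, read off the eigenvalues of a torus on $C_V(u)$, and eliminate configurations by comparing with a second description of that space. They then show that an invariant subspace of $V$ has a positive dimensional stabilizer. We use the idea of this last step for the opposite purpose, namely to show that $\la x,y\ra$ has no proper positive dimensional overgroup. We also compare eigenvalues of a torus, and in our setting the second description is $C_V(y) \cong C_V(x)$, which is forced by the admissibility of $z$.

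The paper is arranged as follows. In Section \ref{s:inv} we show that every invariant function on $X \times Y$ is a class function of $xy$. This takes the place of the structure constant computations in \cite{GM,GLY}. In Section \ref{s:rig} we compare eigenvalues on $C_V(y)$ and $C_V(x)$ to exclude parabolic overgroups, which gives Theorem \ref{t:rigid}(i). Part (ii) is proved in Section \ref{s:gen}. Finally, in Section \ref{s:final} we construct admissible elements whose class is rational in $\Gad$ but not in $G$, and we deduce Theorems \ref{t:main} and \ref{t:all}.

\section*{Notation}

Throughout, $p \geqs 5$ and $k,G,\Gad,V$ are as above. We write $Z(G)=\{\pm 1\}$, and $V_{56}$ is the minimal module for $G$. Both $V$ and $V_{56}$ are irreducible and self-dual. Fix a Borel subgroup $B=TU$ and let $F$ be the standard Frobenius map, acting on the maximal torus $T$ by $t \mapsto t^p$. Set $\Gamma=\Gad^F=E_7(p).2$ and let $S=E_7(p)$ be the image of $G^F$ in $\Gamma$. We write $g \sim h$ for conjugacy in $G$, and $g_s$ for the semisimple part of $g$. The simple, Weyl and induced modules of highest weight $\mu$ are denoted by $L(\mu)$, $\Delta(\mu)$ and $\nabla(\mu)$. A unipotent Jordan block of size $i$ is denoted by $J_i$.

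\section{Preliminaries}\label{s:prel}

Since $p$ is a very good prime for $G$, we have $\dim C_V(g)=\dim C_G(g)$ for all $g \in G$. The same holds for the adjoint module of any simple group in very good characteristic \cite[Section 1.14]{Carter}. We refer to \cite[Section 13.1]{Carter} for dimensions of unipotent classes and their component groups, and to \cite{Lawther} for Jordan forms in exceptional groups.

\subsection{$A_1$-type subgroups}

Choose seven mutually orthogonal roots $\beta_1, \ldots, \beta_7$. They determine commuting $F$-stable subgroups $A^{(i)} \cong {\rm SL}_2(k)$ of $G$. Let $M_i$ be the natural module for $A^{(i)}$ and write $M_I=\bigotimes_{i \in I}M_i$. The indices form a Fano plane, whose lines we take to be
$$123, \; 145, \; 246, \; 347, \; 167, \; 257, \; 356,$$
and as modules for $A^{(1)} \cdots A^{(7)}$ we have
\begin{equation}\label{e:fano}
V=\bigoplus_{i=1}^{7}{\rm Lie}(A^{(i)}) \oplus \bigoplus_{\ell}M_{\ell^{c}}, \qquad V_{56}=\bigoplus_{\ell}M_{\ell}.
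\end{equation}
Here $\ell$ runs over the lines and $\ell^c$ is the complement of $\ell$ (see \cite{Manivel}; the decompositions hold in our characteristic because the centres of the $A^{(i)}$ separate the tensor product summands).

Let $u_i(c)$, $c \in k$, be the root elements for $\beta_i$, parametrized over $\mathbb{F}_p$, and set
$$u(c)=u_1(c)u_2(c)u_3(c)u_4(c), \qquad y_0=u(1).$$
Let $T_3$ be the torus generated by the images of $\beta_5^{\vee}$, $\beta_6^{\vee}$ and $\beta_7^{\vee}$.

\begin{lem}\label{l:y}
The element $y_0$ lies in $Y$ and has the following properties.
\begin{itemize}
\item[{\rm (i)}] Its Jordan form is $[J_4^6,J_3^{16},J_2^{20},J_1^{21}]$ on $V$ and $[J_4,J_3^6,J_2^{14},J_1^6]$ on $V_{56}$. In particular, $\dim Y=70$.
\item[{\rm (ii)}] Every $y_0$-invariant subspace of $V$ is invariant under all $u(c)$.
\item[{\rm (iii)}] $T_3$ is a maximal torus of $C_G(y_0)$, and $C_G(y_0)=C_G(y_0)^0 \times Z(G)$.
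\end{itemize}
\end{lem}

\begin{proof}
By \eqref{e:fano}, the Levi subgroup $C_G(T_3)$ equals $A^{(1)} \cdots A^{(4)}T_3$, and $y_0$ is a regular unipotent element of it. Hence $y_0 \in Y$ and $T_3$ is a maximal torus of $C_G(y_0)$. Part (i) follows from \eqref{e:fano}, since $J_2^{\otimes 2}=[J_3,J_1]$ and $J_2^{\otimes 3}=[J_4,J_2^2]$.

Let $e$ be the sum of the four root vectors corresponding to $u_1, \ldots, u_4$. On each summand of $V$ we have $({\rm ad}\, e)^4=0$ and $u(c)=\exp(c\,{\rm ad}\, e)$. As $p \geqs 5$, the map ${\rm ad}\, e=\log y_0$ is a polynomial in $y_0$, which gives (ii).

Finally, the centralizer of $y_0$ in $\Gad$ is connected. If $-1$ were in $C_G(y_0)^0$, then it would lie in $T_3$. This is impossible because $T_3$ acts trivially on the summand $M_{123}$ of $V_{56}$.
\end{proof}

\subsection{The classes $X$ and $Y$}

Let $n \in N_G(T)$ be the product of Weyl elements from the seven subgroups $A^{(i)}$. Then $n$ inverts $T$, so it represents the longest element $w_0$ of the Weyl group, and $n^2=-1$ by \eqref{e:fano}. Since $n$ fixes no root space, it has trace $-7$ on $V$. Its eigenspaces for $1$ and $-1$ therefore have dimensions $63$ and $70$, and $n \in X$. Every element of $nT$ is $T$-conjugate to $n$. In particular, $X=-X$. Being a semisimple class, $X$ is closed.

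\begin{lem}\label{l:sph}
The group $B$ has a dense orbit on each of $X$ and $Y$. The dense orbit on $X$ contains $n$, and $Y$ meets the coset $nB$.
\end{lem}

\begin{proof}
We have $C_B(n) \leqs B \cap nBn^{-1}=T$, so $C_B(n)=\{t \in T \mid t^2=1\}$ is finite. As $\dim B=70=\dim X$, the $B$-orbit of $n$ is dense.

The class $Y$ has height $3$ by Lemma \ref{l:y}(i), so it has a dense $B$-orbit by the classification of spherical classes in \cite{FR}. Suppose this orbit lies in $BwB$. Carnovale \cite{Carnovale} proves that in good odd characteristic one then has $\dim Y=\ell(w)+{\rm rk}(1-w)$. Since $\dim Y=63+7$, we get $w=w_0$. Finally, each element of $BnB$ is $B$-conjugate to an element of $nB$.
\end{proof}

\subsection{Representation theory}

The first result is Scott's inequality \cite{Scott}.

\begin{lem}\label{l:scott}
Let $H=\la x,y \ra$ and let $W$ be a finite dimensional $kH$-module such that $H$ has no non-zero fixed vector on $W$ or $W^*$. Then
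$$\dim C_W(x)+\dim C_W(y)+\dim C_W(xy) \leqs \dim W.$$
\end{lem}

The next lemma is a general form of \cite[Lemma 2.1]{BT}.

\begin{lem}\label{l:green}
Let $H$ be a finite group with a Sylow $p$-subgroup $P=\la y \ra$ of order $p$, and let $W$ be an indecomposable $kH$-module. Then all Jordan blocks of $y$ on $W$ of size less than $p$ have the same size.
\end{lem}

\begin{proof}
We may assume $W$ is not projective. Set $N=N_H(P)$. By the Green correspondence \cite[Section 10]{Alperin}, $W|_N$ is the sum of a projective module and an indecomposable module $W'$. Now $W'$ is a summand of the module induced from some Jordan block $J_i$ for $P$. As $P$ is normal in $N$, this induced module restricts to $P$ as a sum of copies of $J_i$.
\end{proof}

For a unipotent element $y$ acting on a space $W$, let $r(W)$ be the rank of $(y-1)^3$. If $W'$ is an invariant subspace, then $r(W) \geqs r(W')+r(W/W')$.

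\begin{lem}\label{l:rank}
Suppose $y$ has $a$ Jordan blocks of size $2$ on $W_1$ and $(y-1)^2$ has rank $b$ on $W_2$. Then $r(W_1 \otimes W_2) \geqs ab$.
\end{lem}

\begin{proof}
We may assume $y$ acts on $W_1$ as $J_2$. Then $(y-1)^3$ acts on $W_1 \otimes W_2=W_2 \oplus W_2$ by a block triangular matrix whose off-diagonal block is $3y(y-1)^2$.
\end{proof}

\subsection{Subgroup structure}

We need two theorems of Liebeck and Seitz. The first is taken from \cite[Corollary 2 and Section 10]{LS04}. Here $W_d$ denotes an irreducible module of dimension $d$.

\begin{thm}\label{t:max}
Every proper closed positive dimensional subgroup of $\Gad$ lies in a proper parabolic subgroup or in one of the following subgroups $M$:
\begin{itemize}
\item[{\rm (a)}] $A_1D_6$, $A_1F_4$, $G_2C_3$, $A_1G_2$ or $A_1A_1$;
\item[{\rm (b)}] $A_1$, with $p \geqs 17$, containing regular or subregular unipotent elements;
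\item[{\rm (c)}] $A_7.2$, $A_2A_5.2$, $A_2.2$ or $E_6T_1.2$;
\item[{\rm (d)}] $A_1^3D_4.S_3$, $A_1^7.{\rm PSL}_3(2)$, $(2^2 \times D_4).S_3$ or the normalizer of a maximal torus.
\end{itemize}
In case {\rm (a)}, the preimage of $M$ in $G$ has the composition factors on $V_{56}$ listed in Table~$\ref{tab:56}$, among others.
\end{thm}

\begin{table}[ht]
$$\begin{array}{ll} \hline
M & \mbox{Composition factors} \\ \hline
A_1D_6 & L(1) \otimes W_{12}, \;\; L(0) \otimes W_{32} \\
A_1F_4 & L(1) \otimes W_{26} \\
G_2C_3 & W_7 \otimes W_6 \\
A_1G_2 & L(3) \otimes W_7 \\
A_1A_1 & L(6) \otimes L(3) \\ \hline
\end{array}$$
\caption{Some composition factors of $V_{56}$}
\label{tab:56}
\end{table}

The second is the relevant case of the classification in \cite{LS04b}.

\begin{thm}\label{t:irr}
Let $H$ be a finite subgroup of $\Gad$ acting irreducibly on $V$. Then $H$ is almost simple. Its socle is $E_7(p^a)$ or ${\rm PSU}_3(8)$, or else $p=5$ and its socle is ${\rm M}_{22}$, ${\rm HS}$ or ${\rm Ru}$.
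\end{thm}

We use only the following consequence: if the socle is not $E_7(p^a)$, then $p^2$ does not divide $|H|$ when $p \geqs 7$, and $H$ has no element of order $25$ when $p=5$. This can also be checked from Craven's description of the maximal subgroups of $E_7(q)$ in \cite[Theorem 1.1]{Craven}.

\section{Invariants of pairs}\label{s:inv}

The group $G$ acts on $X \times Y$ by simultaneous conjugation.

\begin{prop}\label{p:inv}
\mbox{}
\begin{itemize}
\item[{\rm (i)}] For each semisimple $z \in G$ there is a pair $(x,y) \in X \times Y$ with $(xy)_s \sim z$.
\item[{\rm (ii)}] The functions $f_{\lambda}(x,y)={\rm tr}(xy,L(\lambda))$, with $\lambda$ dominant, form a basis of $k[X \times Y]^G$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{l:sph}, $Y$ contains an element $y=nb$ with $b \in B$. For $t \in T$, the element $x=tn^{-1}$ lies in $X$ and $xy=tb$. The semisimple part of $tb$ is conjugate to its projection to $T$, which can be chosen freely. This proves (i), and it follows that the $f_{\lambda}$ are linearly independent.

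To see that they span, we count dimensions, using the filtration of Grosshans \cite[Section 15]{Grosshans}. Write $A=k[X]$ and $R=k[Y]$, and set $h(\mu)=\la \mu,2\rho^{\vee} \ra$ for a weight $\mu$, where $2\rho^\vee$ is the sum of the positive coroots. By Lemma \ref{l:sph}, all weight spaces of $A^U$ and $R^U$ have dimension at most $1$. A weight vector in $A^U$ does not vanish at $n$, so its weight is trivial on $\{t \in T \mid t^2=1\}$. Hence every weight of $A^U$ has the form $2\lambda$ with $\lambda$ dominant.

Let $A_m$ be the largest submodule of $A$ all of whose weights $\mu$ satisfy $h(\mu) \leqs m$. Every simple submodule of $A_m/A_{m-1}$ has a highest weight $\mu$ with $h(\mu)=m$, and the vectors of such weights in $A_m$ are fixed by $U$. By Frobenius reciprocity, $A_m/A_{m-1}$ therefore embeds in $\bigoplus_{\mu} \nabla(\mu)$, where $\mu$ runs over the weights of $A^U$ with $h(\mu)=m$. Moreover, $\nabla(\mu)^* \cong \Delta(\mu)$, so
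$$(\nabla(\mu) \otimes R)^G \cong {\rm Hom}_G(\Delta(\mu),R).$$
The right-hand side is the $\mu$-weight space of $R^U$ by \cite[II.2.13]{Jantzen}, so it has dimension at most $1$. Since taking invariants is left exact, we conclude that
\begin{equation}\label{e:count}
\dim (A_{2m} \otimes R)^G \leqs |\{\lambda \mbox{ dominant} \mid h(\lambda) \leqs m\}|.
\end{equation}

Under conjugation, the matrix coefficients of $L(\lambda)$ span a module whose weights $\mu$ satisfy $h(\mu) \leqs 2h(\lambda)$. Thus $f_{\lambda} \in (A_{2m} \otimes R)^G$ whenever $h(\lambda) \leqs m$, and by \eqref{e:count} these functions form a basis of that space. Letting $m$ grow gives (ii).
\end{proof}

\section{Rigidity}\label{s:rig}

In this section we prove Theorem \ref{t:rigid}(i). Fix an admissible element $z$, let $\overline{Y}$ be the closure of $Y$, and set
$$\Omega(z)=\{(x,y) \in X \times \overline{Y} \mid (xy)_s \sim z\}.$$
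This is a closed $G$-stable subset of $G \times G$. It is non-empty by Proposition \ref{p:inv}(i).

\begin{lem}\label{l:key}
Let $(x,y) \in \Omega(z)$ and set $H=\la x,y \ra$.
\begin{itemize}
\item[{\rm (i)}] We have $y \in Y$, and $C_V(y) \cong C_V(x)$ as modules for $C_G(H)$.
\item[{\rm (ii)}] If $W$ is an $H$-submodule of $V$, then $\dim C_W(y)=\dim C_W(x)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W$ be a subquotient of $V|_H$ and let $W^-$ be the $(-1)$-eigenspace of $x$ on $W$. A vector in $C_W(y) \cap W^-$ is negated by $xy$, so it is zero because $z$ is admissible. Thus we have an injective map
\begin{equation}\label{e:inj}
C_W(y) \to W/W^- \cong C_W(x).
\end{equation}
For $W=V$ this gives $\dim C_V(y) \leqs 63$. But $\dim C_V(y) \geqs 63$ for all $y \in \overline{Y}$, with equality only if $y \in Y$. This proves (i). For a submodule $W$, two applications of \eqref{e:inj} give
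$$63 \leqs \dim C_W(y)+\dim C_{V/W}(y) \leqs \dim C_W(x)+\dim C_{V/W}(x)=63,$$
and (ii) follows.
\end{proof}

We now compare the eigenvalues of a torus on the two fixed spaces.

\begin{lem}\label{l:torus}
No pair in $\Omega(z)$ is centralized by a non-trivial torus.
\end{lem}

\begin{proof}
Let $\lambda$ be a cocharacter centralizing $(x,y) \in \Omega(z)$. For a $\lambda$-stable subspace $W$ of $V$, let $Q(W)$ be the sum of the squares of the weights of $\lambda$ on $W$. By Lemma \ref{l:key}(i) we have $Q(C_V(x))=Q(C_V(y))$.

The image of $\lambda$ lies in a maximal torus of $C_G(x)$, which is a subgroup of type $A_7$ and of maximal rank. In an irreducible simply laced root system with Coxeter number $h$ and roots of squared length $2$, we have $\sum_{\alpha}\la \alpha,\lambda \ra^2=2h(\lambda,\lambda)$. The Coxeter numbers of $A_7$ and $E_7$ are $8$ and $18$, so $Q(C_V(x))=\frac{4}{9}Q(V)$.

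By Lemma \ref{l:y}(iii) we may assume that $y=y_0$ and $\lambda=\sum_{i=5}^{7}c_i\beta_i^{\vee}$. Set $c=c_5^2+c_6^2+c_7^2$. The summands in \eqref{e:fano} on which $\lambda$ can act non-trivially contribute as follows.
$$\begin{array}{lcc} \hline
W & Q(W) & Q(C_W(y)) \\ \hline
{\rm Lie}(A^{(5)}A^{(6)}A^{(7)}) & 8c & 8c \\
M_{4567} & 16c & 8c \\
M_{2367} \oplus M_{1357} \oplus M_{1256} & 32c & 16c \\
M_{2345} \oplus M_{1346} \oplus M_{1247} & 16c & 6c \\ \hline
\end{array}$$
Therefore $Q(V)=72c$, so $Q(C_V(x))=32c$, while $Q(C_V(y))=38c$. Hence $c=0$.
\end{proof}

\begin{prop}\label{p:rig}
The set $\Omega(z)$ is a single $G$-orbit. If $(x,y) \in \Omega(z)$, then $H=\la x,y \ra$ lies in no proper parabolic subgroup, $C_V(H)=0$, and $xy$ is regular.
\end{prop}

\begin{proof}
Suppose $\lambda$ is a cocharacter for which $\lim_{c \to 0}\lambda(c) \cdot (x,y)$ exists. The limit lies in $\Omega(z)$ and is centralized by $\lambda$, so $\lambda$ is trivial by Lemma \ref{l:torus}. Thus $H$ lies in no proper parabolic subgroup. By the Hilbert--Mumford criterion \cite{Kempf}, every orbit in $\Omega(z)$ is closed. Invariant functions on the affine variety $X \times \overline{Y}$ separate closed orbits, and by Proposition \ref{p:inv}(ii) they are constant on $\Omega(z)$. So there is only one orbit.

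If $H$ fixes a non-zero vector in $V$, then by the Jordan decomposition it fixes one that is nilpotent or semisimple. In the first case $H$ lies in a proper parabolic subgroup by \cite{Kempf}. In the second it lies in a proper Levi subgroup, since $p$ is very good. Hence $C_V(H)=0$. As $V$ is self-dual, Lemma \ref{l:scott} gives $\dim C_V(xy) \leqs 133-63-63=7$, so $xy$ is regular.
\end{proof}

Together with Lemma \ref{l:key}(i), this proves Theorem \ref{t:rigid}(i).

\section{Generation}\label{s:gen}

Next we prove Theorem \ref{t:rigid}(ii). Fix $(x,y) \in \Omega(z)$ with $y=y_0$. We use the same letters for the images of $x$ and $y$ in $\Gad$, so $x$ is now an involution. Set $H=\la x,y \ra \leqs \Gad$. This group is finite because $k=\overline{\mathbb{F}}_p$.

\begin{lem}\label{l:factor}
Let $M$ be a reductive subgroup of $\Gad$ with $H \leqs M$ and $y \in M^0$. Let $L$ be a simple factor of $M^0$ that is normalized by $H$, and assume $p$ is very good for $L$.
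\begin{itemize}
\item[{\rm (i)}] If $x$ induces an inner automorphism of $L$, then the projection of $y$ to $L$ lies in a class of dimension $\frac{1}{2}(\dim L+{\rm rank}\, L)$.
\item[{\rm (ii)}] $L$ is not of type $A_2$ or $A_7$.
\end{itemize}
\end{lem}

\begin{proof}
The submodule $W={\rm Lie}(L)$ is self-dual and has no non-zero $H$-fixed vector. Lemma \ref{l:key}(ii) gives $\dim C_L(y)=\dim C_L(x)$. If $x$ is inner on $L$ then so is $xy$, and thus $\dim C_W(xy) \geqs {\rm rank}\, L$. By Lemma \ref{l:scott},
\begin{equation}\label{e:inner}
2\dim C_L(x) \leqs \dim L-{\rm rank}\, L.
\end{equation}
The reverse inequality holds for every automorphism of order at most $2$, since its fixed group has a dense orbit on the flag variety. This proves (i).

Suppose $L=A_2$ or $A_7$. An inner automorphism of order at most $2$ has a centralizer of dimension at least $4$ or $31$, respectively, which contradicts \eqref{e:inner}. So $x$ is outer, and $\dim C_L(x)$ is $3$ for $A_2$, and $28$ or $36$ for $A_7$. However, unipotent classes have even dimension, so $\dim C_L(y)$ is even for $A_2$ and odd for $A_7$. This contradiction proves (ii).
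\end{proof}

\begin{prop}\label{p:irr}
The group $H$ acts irreducibly on $V$.
\end{prop}

\begin{proof}
Suppose not, and let $D$ be the stabilizer in $\Gad$ of a proper non-zero $H$-submodule. Then $D$ is a proper closed subgroup, and it contains every $u(c)$ by Lemma \ref{l:y}(ii). (This use of a unipotent element with small Jordan blocks goes back to \cite{LS98}.) So $D$ has positive dimension. By Proposition \ref{p:rig}, it lies in one of the subgroups $M$ listed in Theorem \ref{t:max}, and $y \in M^0$. We take the four cases in turn.

\medskip
\noindent \emph{Case (a).} Write $y=y_1y_2$ according to the two simple factors of $M$. Lemma \ref{l:factor}(i) determines the dimension of the class of each $y_i$, and in particular both are non-trivial. We will show that $r(V_{56}) \geqs 2$, whereas $r(V_{56})=1$ by Lemma \ref{l:y}(i).

If $M=A_1G_2$ or $A_1A_1$, then Table \ref{tab:56} gives a composition factor $L(3) \otimes W$ with $\dim W \geqs 2$. Since $y$ acts on $L(3)$ as $J_4$, we get $r(L(3) \otimes W) \geqs \dim W$.

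If $M=A_1F_4$, then the class of $y_2$ has dimension $28$. So it is $A_1\tilde{A}_1$, with Jordan form $[J_3^3,J_2^6,J_1^5]$ on $W_{26}$. If $M=G_2C_3$, then the two classes have dimensions $8$ and $12$. So $y_1$ acts as $[J_3,J_2^2]$ on $W_7$ and $y_2$ acts as $[J_2^3]$ on $W_6$. In both cases Lemma \ref{l:rank} gives $r(V_{56}) \geqs 3$.

Now assume $M=A_1D_6$, so the class of $y_2$ has dimension $36$. By Lemma \ref{l:rank}, we may assume that $(y_2-1)^2$ has rank at most $1$ on $W_{12}$. All classes with this property lie in the closure of the class with Jordan form $[J_3,J_2^4,J_1]$, which has dimension $36$. So this is the Jordan form of $y_2$, and $r(L(1) \otimes W_{12}) \geqs 1$.

Decompose $W_{12}$ as an orthogonal sum of three $4$-spaces on which $y_2$ acts as $[J_3,J_1]$, $[J_2^2]$ and $[J_2^2]$. Each $4$-space gives a pair of ${\rm SL}_2$ subgroups. The element $y_2$ projects non-trivially to both members of the first pair, and to one member of each of the other pairs. The half-spin module $W_{32}$ is the sum of the four tensor products of natural modules obtained by choosing one member from each pair, subject to a parity condition. On one of these $y_2$ acts as $J_2^{\otimes 3}$. Hence $r(W_{32}) \geqs 1$ and $r(V_{56}) \geqs 2$.

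\medskip
\noindent \emph{Case (b).} The non-trivial unipotent elements of $M$ are regular or subregular in $\Gad$, so they do not lie in $Y$.

\medskip
\noindent \emph{Case (c).} The first three subgroups are excluded by Lemma \ref{l:factor}(ii). If $M=E_6T_1.2$, then $y$ acts trivially on the $H$-invariant line ${\rm Lie}(T_1)$. By Lemma \ref{l:key}(ii), so does $x$. This contradicts $C_V(H)=0$.

\medskip
\noindent \emph{Case (d).} As $y \in M^0$, the group $M^0$ is not a torus. If $M^0=A_1^3D_4$ or $A_1^7$, then the involution $x$ permutes an odd number of $A_1$ factors, so it normalizes one of them. Hence $M^0\la x \ra$ lies in the normalizer $A_1D_6$ of that factor. If $M=(2^2 \times D_4).S_3$, then $M^0\la x \ra$ centralizes an involution in the normal subgroup $2^2$, so it lies in $A_1D_6$, $A_7.2$ or $E_6T_1.2$. The arguments in cases (a) and (c) use only that $H \leqs M$ and $y \in M^0$, so they exclude all these possibilities.
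\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}{\rm (ii)}]
By Proposition \ref{p:irr}, Theorem \ref{t:irr} applies to $H$. On $V$, the element $y$ has Jordan blocks of four different sizes less than $p$, so $p^2$ divides $|H|$ by Lemma \ref{l:green}. This gives the result for $p \geqs 7$.

Suppose $p=5$. Since $xy$ is regular, its unipotent part is a regular unipotent element of $C_G((xy)_s)$. By hypothesis, this centralizer is $E_6T_1$ or $G$. Hence $H$ contains an element of order $25$, and again the socle of $H$ is $E_7(p^a)$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:all}}\label{s:final}

We say that a semisimple element $z \in G$ is \emph{rational up to sign} if $z^m \sim \pm z$ for every integer $m$ coprime to its order.

\subsection{Semisimple elements}

\begin{lem}\label{l:elts}
Let $N \in \{2,3,7,11,19\}$ with $N \ne p$. Then there is an admissible element $z \in G$, rational up to sign, such that $z^p \sim \left(\frac{N}{p}\right)z$. If $N=2$, then we may take $C_G(z)=E_6T_1$.
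\end{lem}

\begin{proof}
Let $\tau$ be twice the minuscule fundamental coweight. This is a cocharacter of $T$ with $\tau(-1)=-1$, and its image is central in a Levi subgroup $E_6T_1$. We have
$$V={\rm Lie}(E_6T_1) \oplus W_{27} \oplus W_{27}^*,$$
and $\tau(c)$ acts on the three summands as $1$, $c^2$ and $c^{-2}$. Note that every element of $T$ is conjugate to its inverse. Let $\zeta_m \in k$ denote a primitive $m$-th root of unity.

For $N=2$ take $z=\tau(\zeta_8)$, and for $N=3$ take $z=\tau(\zeta_{12})$. The non-trivial eigenvalues on $V$ have order $4$ and $6$, respectively, so $z$ is admissible. The remaining claims follow from the relations $\zeta_8^3=-\zeta_8^{-1}$ and $\zeta_{12}^5=-\zeta_{12}^{-1}$.

Now let $N \in \{7,11,19\}$, so that $-1$ is not a square modulo $N$. We claim that there is a semisimple element $s \in E_6$ of odd order with the following properties:
\begin{itemize}
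\item[(1)] $1$ is not an eigenvalue of $s$ on $W_{27}$;
\item[(2)] if $m$ is coprime to the order of $s$, then $s^m$ is $E_6$-conjugate to $s^{\epsilon}$, where $\epsilon=\left(\frac{m}{N}\right)$.
\end{itemize}
Granting this, set $z=\tau(\zeta_4)s$. The eigenvalues of $z$ on ${\rm Lie}(E_6T_1)$ have odd order. On $W_{27} \oplus W_{27}^*$ they are the negatives of those of $s$. So $z$ is admissible by (1). By (2),
$$z^m \sim \tau(\zeta_4)^ms^{\epsilon} \sim \tau(\zeta_4)^{m\epsilon}s=(-1)^{(m-1)/2}\epsilon\, z.$$
For $m=p$, the sign is $\left(\frac{N}{p}\right)$ by quadratic reciprocity.

It remains to construct $s$. In (2) it suffices to treat the case $\epsilon=1$. Write $d(a_1, \ldots, a_j)$ for the diagonal matrix with entries $\zeta_N^{a_i}$.

For $N=7$ and $11$ we use the subgroup $A_5A_1$ of $E_6$. Up to duality, it acts on $W_{27}$ as $(W_6 \otimes W_2) \oplus \Lambda^2(W_6)^*$. Let $s$ be the image of
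$$(d(1,2,4,1,2,4),\, 1) \;\; \mbox{if $N=7$}, \qquad (d(1,3,4,5,9,0),\, g) \;\; \mbox{if $N=11$},$$
where $g \in {\rm SL}_2(k)$ has order $3$. Multiplication by a square modulo $N$ permutes the six exponents, and $g$ is conjugate to $g^{-1}$, so (2) holds. No two of the six exponents have sum zero modulo $N$, so $s$ has no fixed vector on $\Lambda^2(W_6)^*$. Its eigenvalues on $W_6 \otimes W_2$ have order $7$ if $N=7$, and order divisible by $3$ if $N=11$. This gives (1).

For $N=19$ we use the subgroup $A_2^3$. It acts on $W_{27}$ as
$$(P_1 \otimes P_2^*) \oplus (P_2 \otimes P_3^*) \oplus (P_3 \otimes P_1^*),$$
where the $P_i$ are the natural modules, and an element of $E_6$ permutes the three factors cyclically. Let $s$ be the image of
$$(d(1,7,11),\; d(4,9,6),\; d(16,17,5)).$$
The three sets of exponents are disjoint, which gives (1). They are permuted cyclically by multiplication by $4$, and $4$ generates the group of squares modulo $19$. This gives (2).
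\end{proof}

\subsection{Descent to $\Q$}

Let $\Pi$ be the \'etale fundamental group of $\mathbb{P}^1_{\Q} \setminus \{0,1,\infty\}$ and let $\pi \trianglelefteq \Pi$ be the geometric fundamental group. By Riemann's existence theorem, $\pi$ is the profinite group generated by inertia generators $\gamma_0,\gamma_1,\gamma_{\infty}$, subject to the single relation $\gamma_0\gamma_1\gamma_{\infty}=1$. Let $\chi$ be the cyclotomic character. For $\delta \in \Pi$, the element $\delta\gamma_i\delta^{-1}$ is $\pi$-conjugate to $\gamma_i^{\chi(\delta)}$ (see \cite[Chapter I]{MM}). The next lemma is the usual rigidity argument, applied with classes of the algebraic group.

\begin{lem}\label{l:desc}
Suppose $z$ is rational up to sign and satisfies the hypotheses of Theorem {\rm \ref{t:rigid}(ii)}. Then the image of $\Omega(z)$ in $\Gad \times \Gad$ contains a pair $(x,y)$ with $S \leqs \la x,y \ra \leqs \Gamma$. For any such pair there is a continuous homomorphism $\varphi:\Pi \to \Gamma$ with $\varphi(\gamma_0)=x$ and $\varph i(\gamma_1)=y$.
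\end{lem}

\begin{proof}
Let $\Omega$ be the image of $\Omega(z)$. As $X=-X$, it consists of all pairs $(x,y)$ such that $x$, $y$ and $(xy)_s$ lie in the images of $X$, $Y$ and the class of $z$, respectively. By Theorem \ref{t:rigid}, $\Omega$ is a single $\Gad$-orbit and each of its pairs generates an irreducible group on $V$. By Schur's lemma, $\Gad$ acts freely on $\Omega$.

Since $z^p \sim \pm z$, the set $\Omega$ is $F$-stable. By Lang's theorem it contains an $F$-fixed pair $(x,y)$, and Theorem \ref{t:rigid}(ii) gives $S \leqs \la x,y \ra \leqs \Gamma$. As the action is free, any two $F$-fixed pairs in $\Omega$ are conjugate by a unique element, and this element lies in $\Gamma$.

Define $\varphi$ on $\pi$ by $\varphi(\gamma_0)=x$ and $\varphi(\gamma_1)=y$. Let $\delta \in \Pi$ and put $x'=\varphi(\delta\gamma_0\delta^{-1})$ and $y'=\varphi(\delta\gamma_1\delta^{-1})$. If $m$ is an integer congruent to $\chi(\delta)$ modulo $|\Gamma|$, then $x'$, $y'$ and $x'y'$ are conjugate to $x^m$, $y^m$ and $(xy)^m$. The three classes defining $\Omega$ are stable under taking $m$-th powers, so $(x',y') \in \Omega$. Hence there is a unique $g_{\delta} \in \Gamma$ such that
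$$\varphi(\delta\gamma\delta^{-1})=g_{\delta}\varphi(\gamma)g_{\delta}^{-1} \quad \mbox{for all $\gamma \in \pi$.}$$
By uniqueness, $\delta \mapsto g_{\delta}$ is a continuous homomorphism extending $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $N \in \{2,3,7,11,19\}$ with $\left(\frac{N}{p}\right)=-1$, taking $N=2$ if $p=5$. Let $z$ be the element in Lemma \ref{l:elts}, so $z^p \sim -z$, and let $(x,y)$ and $\varphi$ be as in Lemma \ref{l:desc}. Choose $(\hat{x},\hat{y}) \in \Omega(z)$ with image $(x,y)$.

First we show that $z$ is not conjugate to $-z$. Otherwise $(-\hat{x},\hat{y}) \in \Omega(z)$, so some $g \in G$ conjugates $(\hat{x},\hat{y})$ to $(-\hat{x},\hat{y})$. The image of $g$ in $\Gad$ centralizes the irreducible group $\la x,y \ra$, so $g$ is central. This gives $\hat{x}=-\hat{x}$, which is absurd.

Next suppose that $xy \in S$. Then $\hat{x}\hat{y}$ is fixed by $F$, and so is its semisimple part. Hence $z \sim F(z) \sim z^p \sim -z$, a contradiction. We conclude that $\la x,y \ra=\Gamma$.

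Thus $\varphi(\pi)=\varphi(\Pi)=\Gamma$, and $\varphi$ defines a regular extension $E/\Q(t)$ with group $\Gamma$, unramified outside $\{0,1,\infty\}$. The fixed field $E^S$ is a regular quadratic extension of $\Q(t)$. It is unramified at $1$ because $y \in S$, so $E^S=\Q(\sqrt{ct})$ for some $c \in \Q^{\times}$. This is a rational function field over $\Q$, and $E/E^S$ is a regular extension with group $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Apply Lemma \ref{l:desc} with $z=1$. Both $y$ and $xy$ are unipotent, so $\varphi(\pi)=S$. The centralizer of $y_0$ in $\Gad$ is connected, so by Lang's theorem we may assume that $y=y_0$. By Lemma \ref{l:y}(iii), each element of $C_{\Gamma}(y)$ has a unique lift to $C_G(y_0)^0$, and this lift is necessarily $F$-fixed. Therefore $C_{\Gamma}(y) \leqs S$.

Let $\delta \in \Pi$ and let $m \in \mathbb{F}_p^{\times}$ be the reduction of $\chi(\delta)$. Choose $c \in k$ with $c^2=m$ and set $g=\prod_{i=1}^{7}\beta_i^{\vee}(c)$. Then $gyg^{-1}=y^m$. Since $\prod_i\beta_i^{\vee}(-1)=n^2=-1$, we have $F(g)=\left(\frac{m}{p}\right)g$. So the image of $g$ lies in $\Gamma$, and it lies in $S$ precisely when $m$ is a square.

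Now $\varphi(\delta)y\varphi(\delta)^{-1}$ is $S$-conjugate to $y^m$. As $C_{\Gamma}(y) \leqs S$, it follows that $\varphi(\delta) \in S$ if and only if $m$ is a square, that is, if and only if $\delta$ fixes $\sqrt{p^*}$. Hence $\varphi$ defines a Galois extension of $\Q(t)$ with group $\Gamma$ and field of constants $\Q(\sqrt{p^*})$. This shows that $S$ is regular over $\Q(\sqrt{p^*})$, and Hilbert's irreducibility theorem shows that $\Gamma$ is a Galois group over $\Q$.
\end{proof}

\end{document}
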